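\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\bk}{\mathbf k}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\i}{\mathrm i}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Singular continuous spectrum with Coulomb decay]{Singular continuous spectrum for Schr\"odinger operators with Coulomb decay in every dimension $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
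In dimension one, a potential of size $O(|x|^{-1})$ cannot produce singular continuous spectrum, by theorems of Kiselev and Liu. Gol\'enia and Mandich recorded the higher dimensional case as an open problem. We show that the statement fails in every dimension $d\geq2$. For the standard and for the Molchanov--Vainberg Laplacian on $\Z^d$, we construct a real potential $V(n)=O(|n|^{-1})$ whose singular continuous spectrum is the entire essential spectrum, although the wave operators exist. An arbitrarily small Coulomb constant $A$ already allows intervals of singular continuous spectrum. The same holds on $\R^d$, where we obtain an interval $[0,cA^2]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S_j$ be the unit shift in the $j$th coordinate of $\Z^d$, and put $\Delta_j:=(S_j+S_j^*)/2$. The standard Laplacian and the Molchanov--Vainberg Laplacian \cite{MV} are the operators
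\[
\Delta:=\sum_{j=1}^d\Delta_j,\qquad D:=\prod_{j=1}^d\Delta_j\qquad\text{on }\ell^2(\Z^d).
\]
We treat them together with $-\Delta_{\R^d}$ on $L^2(\R^d)$, and write $H_0$ for any of the three. These are the Fourier multipliers with symbols
\[
h(\xi)=\sum_j\cos\xi_j,\qquad h(\xi)=\prod_j\cos\xi_j,\qquad h(\xi)=|\xi|^2 .
\]
Their spectra $[-d,d]$, $[-1,1]$ and $[0,\infty)$ are purely absolutely continuous (a.c.). We study $H_V:=H_0+V$ for real potentials with Coulomb decay,
\begin{equation}\label{coulomb}
|V(x)|\leq A\jx^{-1},\qquad \jx:=(1+|x|^2)^{1/2}.
\end{equation}
The question is whether $H_V$ can have singular continuous (s.c.)\ spectrum.

If $V=O(|x|^{-1-\epsilon})$ it cannot, in any dimension; see \cite{Ag} for $\R^d$, \cite{BS} for $\Delta$ and \cite{GM1} for $D$. On the half-line, Kiselev \cite{Ki} proved that \eqref{coulomb} still excludes s.c.\ spectrum, whatever the value of $A$. He also showed that this fails once $A$ is replaced by any function tending to infinity. Liu \cite{Li} proved the absence of s.c.\ spectrum under \eqref{coulomb} for the one-dimensional lattice operator.

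For $d\geq2$, Gol\'enia and Mandich \cite{GM1,GM2} obtain bands free of s.c.\ spectrum when the difference between $V$ and a fixed shift of $V$ decays fast enough. Both articles state that the absence of s.c.\ spectrum under \eqref{coulomb} is open for $d\geq 2$, and offer their results as a step towards this problem. Two recent works are related. Ganguly and Liu \cite{GL} show that $|n|^{-1}$ is the critical power for embedded eigenvalues at non-critical energies on $\Z^2$. Becker and Yang \cite{BY} disprove Simon's $L^2$ conjecture on $\R^d$, $d\geq2$, with potentials that are small in an averaged sense and give pure point spectrum. Neither decides the question. We settle it as follows.

\begin{theorem}\label{thm1}
Let $d\geq2$ and let $H_0=\Delta$ or $D$. There is a real potential $V(n)=O(|n|^{-1})$ such that
\[
\sigma_{\mathrm{sc}}(H_0+V)=\sigma_{\mathrm{ac}}(H_0+V)=\sigma(H_0).
\]
\end{theorem}

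This is the case of large $A$ in the next result, which also covers $\R^d$.

\begin{theorem}\label{thm2}
For each $d\geq2$ there is $c_d>0$ with the following property. Let $H_0$ be $\Delta$, $D$ or $-\Delta_{\R^d}$, and let $A>0$. There is a real potential $V$ satisfying \eqref{coulomb} such that
\begin{enumerate}
\item $\sigma_{\mathrm{sc}}(H_V)\supset\{h(\xi):|\nabla h(\xi)|<c_dA\}$,
\item the strong limits of $e^{\i tH_V}e^{-\i tH_0}$ as $t\to\pm\infty$ exist, so that $\sigma_{\mathrm{ac}}(H_V)=\sigma(H_0)$.
\end{enumerate}
Such potentials are dense, for the uniform norm, among all real potentials satisfying \eqref{coulomb}.
\end{theorem}

The set in (1) contains an interval for every $A>0$. On $\R^d$ it is $[0,c_d^2A^2/4)$. By the short range results quoted above, the power $-1$ cannot be improved in either theorem.

We describe the proof and its sources. The outer scheme is Kiselev's \cite{Ki}. One changes the potential far away so that each embedded eigenvalue splits into two, each with half the spectral weight, and one obtains a Cantor measure in the limit. Every eigenvalue needs its own Wigner--von Neumann term \cite{NW} of size $|x|^{-1}$. In dimension one these terms pile up. In higher dimension, an eigenfunction which looks locally like a standing plane wave needs a potential of size $|x|^{-1}$ only near one axis. This is known from the examples of Ionescu--Jerison \cite{IJ} and Frank--Simon \cite{FS}; see also \cite{Cu}. So different eigenvalues can be given different narrow cones.

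The difficulty is that one real potential must solve many eigenvalue equations exactly, and each equation imposes infinitely many conditions. We treat $V$ as an unknown, as in the work on persistence of a single embedded eigenvalue \cite{AHM,DMS}. Our main observation concerns eigenfunctions $\psi_j$ that are each built from $3d+1$ standing waves with generic momenta. For these, the adjoint of the linearized problem,
\[
(H_V-E_j)u_j=0\quad\text{for all }j,\qquad \sum_j\psi_ju_j=0,
\]
satisfies a Liouville theorem at infinity (Lemma \ref{liouville}). If two energies coincide, exactly one solution survives. It corresponds to conservation of the Wronskian, and we prove estimates modulo this solution that remain uniform as the two energies separate. Solving an underdetermined equation through its adjoint is familiar from Corvino's gluing method \cite{Co}, and deriving estimates from a Liouville theorem is in the spirit of \cite{Si}. Table \ref{table} lists the four operations we then perform.

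\begin{table}[ht]
\begin{tabular}{l|l|c}
Operation & Effect & Case of Proposition \ref{correction}\\ \hline
Birth & adds a polynomially growing solution & I\\
Trapping & turns that solution into an eigenfunction & II\\
Splitting & separates a double eigenvalue & III\\
Narrowing & shrinks the cones & III
\end{tabular}
\medskip
\caption{The operations of Section \ref{secOps}.}\label{table}
\end{table}

Some questions remain. The constant $c_d$ is far from optimal. Our s.c.\ measures live on very thin Cantor sets, and the method gives no lower bound on their Hausdorff dimension. We also make no claim about potentials that satisfy the shift condition of \cite{GM1}.

The article is organized as follows. Section \ref{secLiou} contains the Liouville theorem and Section \ref{secReg} a weighted commutator estimate. Section \ref{secCorr} turns approximate solutions into exact ones, and Section \ref{secFormal} constructs the approximate solutions. The four operations are in Section \ref{secOps}, and the theorems are proved in Section \ref{secProof}. The choice of momenta is justified in the Appendix, Section \ref{secApp}.

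\smallskip
\noindent\textbf{Notation:} We set $\X:=\Z^d$ for $\Delta$ and $\X:=\R^d$ for $-\Delta_{\R^d}$. For $D$ we set $\X:=\{n\in\Z^d:n_1\equiv\dots\equiv n_d \bmod 2\}$. Since $D$ is a direct sum over the cosets of $\X$, it suffices to work on $\X$ and to use a finitely supported potential on the other cosets. Momenta belong to the dual group $\widehat\X$. Balls $B(x,r)$ and integrals refer to $\X$, with counting or Lebesgue measure. Test functions are finitely supported on a lattice and belong to $C_c^\infty$ on $\R^d$. We fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R(x):=\chi(|x|/R)$.

On $\R^d$ we use the following interior estimates without comment; on a lattice their analogues are trivial. Bounds on $u$ and $H_0u$ in $L^p_{\mathrm{loc}}$ give compactness in $L^p_{\mathrm{loc}}$ for $p=1,2$, and local bounds on $\nabla u$ for $p=\infty$. A solution of $(H_V-E)u=f$ is locally bounded in terms of its local $L^1$ norm and the local supremum of $f$.

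\section{Generic momenta and a Liouville theorem}\label{secLiou}

\subsection{Families of momenta}
Fix $A>0$ and put $\nu:=c_dA$; the constant $c_d$ is chosen in Section \ref{secOps}. Write $v:=\nabla h$ and $\Sigma_E:=h^{-1}(E)$. Let $\mathcal T$ be the finite set consisting of $0$ and the critical values of $h$. Set
\[
I:=\{h(\xi):|v(\xi)|<\nu\}\setminus\mathcal T,\qquad \cE:=I\cap(\sqrt2+\mathbb Q).
\]
The set $I$ is open. The set $\cE$ is countable, dense in $I$, and contains no two opposite numbers.

Let $m:=3d+1$. A \emph{family} $Y$ of energy $E_Y\in\cE$ is an $m$-tuple of points of $\Sigma_{E_Y}\cap\{|v|<\nu\}$. We write $\pm Y:=Y\cup(-Y)$.

\begin{lemma}\label{generic}
There is a countable set $\cY$ of families with the following properties. For each $E\in\cE$, its members of energy $E$ are dense among all families of energy $E$. If $\cP\subset\cY$ is finite and $X$ is the list of all its momenta, then:
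\begin{enumerate}
\item[(G1)] Any $d$ of the vectors $v(\xi)$, $\xi\in X$, are linearly independent.
\item[(G2)] For $k\in\Z^X\setminus\{0\}$, the momentum $\eta_k:=\sum_\xi k_\xi\xi$ is not zero. If $\sum_\xi|k_\xi|\geq2$ and $k$ does not vanish on $Y\in\cP$, then $h(\eta_k)\neq E_Y$.
\item[(G3)] If $Y\in\cP$ and $\zeta\in\Sigma_{E_Y}\setminus\pm X$, then at least two momenta $\xi\in Y$ satisfy
\[
h(\zeta+\xi-\xi')\neq h(\xi')\qquad\text{for all }\xi'\in\pm X\setminus\{\xi\}.
\]
\end{enumerate}
\end{lemma}

The proof is in Section \ref{secApp}. From now on all families are taken from $\cY$.

\subsection{The Liouville theorem}
Vectors are indexed by $\{1,\dots,N\}$ or by $\{0,\dots,N\}$, and the dot product is bilinear. A matrix $J=\mathrm{diag}(E_j)$ with entries in $\cE$ is \emph{simple} if its entries are distinct. It is \emph{paired} if $E_0=E_1$ is the only coincidence. In the paired case we put
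\[
a^\perp:=(a_1,-a_0,0,\dots,0),\qquad a^\sharp:=(a_1,a_0,0,\dots,0).
\]
In the simple case we put $a^\perp=a^\sharp:=0$, and the real parameter $\mu$ below is always $0$.

A \emph{model} for $J$ is a vector valued function
\[
\Phi(x)=\sum_{Y\in\cP}\ \sum_{\xi\in\pm Y}a_\xi e^{\i\xi\cdot x}\,e_Y ,\qquad a_{-\xi}=\overline{a_\xi}.
\]
Here $\cP\subset\cY$ is finite, and $a_\xi=0$ for at most one $\xi$ in each $Y$. The $e_Y$ are nonzero real vectors which span the whole space and satisfy $Je_Y=E_Ye_Y$. The components of a model are linearly independent functions.

\begin{lemma}\label{liouville}
Let $\Phi$ be a model for a simple or paired $J$. Let $u$ be real and vector valued, with $\int_{B(x,1)}|u|$ polynomially bounded. If
\[
(H_0-J)u+\mu\Phi^\sharp=0\qquad\text{and}\qquad\Phi\cdot u=0,
\]
then $\mu=0$ and $u$ is a constant multiple of $\Phi^\perp$.
\end{lemma}

\begin{proof}
Since $(H_0-J)\Phi^\sharp=0$, we have $(H_0-E_j)^2u_j=0$. So the distribution $\widehat u_j$ is supported in $\Sigma_{E_j}$, and the Fourier transform of $u_Y:=e_Y\cdot u$ is supported in $\Sigma_{E_Y}$. The second equation reads
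\[
\sum_{Y\in\cP}\ \sum_{\xi\in\pm Y}a_\xi\,\widehat u_Y(\cdot-\xi)=0 .
\]
Let $\zeta\in\Sigma_{E_Y}\setminus\pm X$. One of the two momenta $\xi$ given by (G3) has $a_\xi\neq0$. All other terms of the sum vanish near $\zeta+\xi$, so $\widehat u_Y=0$ near $\zeta$. As the $e_Y$ span, $\widehat u$ is supported in $\pm X$. Thus
\[
u=\sum_{\xi\in\pm X}P_\xi(x)e^{\i\xi\cdot x},
\]
where $P_\xi$ is a polynomial with values in $\ker(J-h(\xi))$.

By (G2), the sums $\xi+\xi'$ over unordered pairs in $\pm X$ with $\xi'\neq-\xi$ are distinct and nonzero. Hence $\Phi\cdot u=0$ gives
\begin{equation}\label{pairs}
a_\xi\,e_Y\cdot P_{\xi'}+a_{\xi'}\,e_{Y'}\cdot P_\xi=0\qquad(\xi\in\pm Y,\ \xi'\in\pm Y',\ \xi'\neq-\xi).
\end{equation}
The choice $\xi'=\xi$ gives $e_Y\cdot P_\xi=0$ when $a_\xi\neq0$. When $a_\xi=0$, the same follows by choosing $\xi'\in Y$ with $a_{\xi'}\neq0$. Therefore $P_\xi=0$ whenever $h(\xi)$ is a simple eigenvalue of $J$. This finishes the simple case.

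In the paired case consider the families of energy $E_0$. For these, $P_\xi=t_\xi e_Y^\perp$ with scalar polynomials $t_\xi$. If $e_Y$ and $e_{Y'}$ are not parallel, \eqref{pairs} says that $a_\xi t_{\xi'}=a_{\xi'}t_\xi$. These vectors span a plane, so there is one polynomial $\alpha$ with $t_\xi=\alpha a_\xi$ for all such $\xi$. Thus $u=\alpha\Phi^\perp$. For each $\xi\in\pm Y$ of energy $E_0$ with $a_\xi\neq0$, the first equation becomes
\[
\big(-\i\,v(\xi)\cdot\nabla\alpha+\text{terms with higher derivatives of }\alpha\big)\,e_Y^\perp+\mu\, e_Y^\sharp=0 .
\]
If $\deg\alpha\geq2$, the top homogeneous part of $\alpha$ is annihilated by all these $v(\xi)\cdot\nabla$, which contradicts (G1). So $\alpha$ is affine. Comparing $\xi$ with $-\xi$ gives $\mu=0$ and $v(\xi)\cdot\nabla\alpha=0$. By (G1) again, $\alpha$ is constant.
\end{proof}

\section{Regular energies: a weighted commutator estimate}\label{secReg}

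Let $\cV$ be the set of real potentials with $\sup\jx|V(x)|<A$, with the topology of uniform convergence. We call $(V,E)\in\cV\times\R$ \emph{regular} if there are $M,C>0$ such that
\begin{equation}\label{reg}
\|\jx^Mu\|_2\leq C\|\jx^{M+1}(H_{V'}-E')u\|_2
\end{equation}
for all test functions $u$ and all $(V',E')$ in a neighborhood of $(V,E)$ in $\cV\times\R$. Regularity is an open condition by definition. For $(V',E')$ in this neighborhood it has two consequences.
\begin{enumerate}
\item[(R1)] An exponentially decaying solution of $(H_{V'}-E')u=0$ is zero. This follows by approximating $u$ with test functions.
\item[(R2)] If $f$ is real, bounded and compactly supported, then $(H_{V'}-E')\phi=f$ has a real solution $\phi=O(\jx^{M+1})$. Indeed, the Hahn--Banach theorem gives a solution with $\jx^{-M-1}\phi\in L^2$.
\end{enumerate}
A regular energy may well be an eigenvalue, with an eigenfunction of moderate decay. The proof of the next lemma is a commutator computation of Froese--Herbst type \cite{FH}; related estimates on $\Z^2$ are in \cite{GL}.

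\begin{lemma}\label{carleman}
If $V\in\cV$ and $E\notin\mathcal T$ is not an eigenvalue of $H_V$, then $(V,E)$ is regular. In particular, the set of $E\in\cE$ with $(V,E)$ regular is dense in $I$.
\end{lemma}

\begin{proof}
Let $\mathbf v:=\i[H_0,x]$ be the Fourier multiplier with symbol $v$, and let $\mathbb A:=(x\cdot\mathbf v+\mathbf v\cdot x)/2$. Then $\i[H_0,\mathbb A]=|\mathbf v|^2$. Put $P:=H_0-E'$ and $Q:=P+\i M\jx^{-2}\mathbb A$. Taylor's formula for the weight gives
\[
\jx^MP\jx^{-M}=Q+\mathcal R,\qquad\text{with }\jx\mathcal R\jx\text{ bounded}.
\]
For $f:=\jx^Mu$ we have
\[
\mathrm{Im}\langle\mathbb Af,Qf\rangle=\tfrac12\|\mathbf vf\|_2^2+M\|\jx^{-1}\mathbb Af\|_2^2 .
\]
The Cauchy--Schwarz inequality then gives $\|\mathbf vf\|_2\leq(2M)^{-1/2}\|\jx Qf\|_2$. Let $\Gamma$ be the norm on the right of \eqref{reg}. Since $Qf=\jx^M(H_{V'}-E')u-V'f-\mathcal Rf$, we get
\begin{align*}
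\|\jx Qf\|_2&\leq\Gamma+A\|f\|_2+C_M\|\jx^{-1}f\|_2,\\
\|\langle\mathbf v\rangle^{-1}Pf\|_2&\leq\Gamma+C_M\|\jx^{-1}f\|_2 .
\end{align*}
The second line uses that $\langle\mathbf v\rangle^{-1}\jx^{-2}\mathbb A\jx$ is bounded. As $E$ is not a critical value, $\|f\|_2\leq C_E(\|\mathbf vf\|_2+\|\langle\mathbf v\rangle^{-1}Pf\|_2)$ for $E'$ near $E$. Choose $M\geq1$ with $C_EA(2M)^{-1/2}\leq1/2$. Then
\[
\|\jx^Mu\|_2\leq C\big(\Gamma+\|\jx^{M-1}u\|_2\big)
\]
uniformly for $V'\in\cV$ and $E'$ near $E$.

If $(V,E)$ were not regular, there would be $(V_k,E_k)\to(V,E)$ and $u_k$ with $\|\jx^Mu_k\|_2=1$ and $\Gamma_k\to0$. A subsequence of $\jx^{M-1}u_k$ converges in $L^2$, and the limit is nonzero by the last estimate. This produces an eigenfunction of $H_V$ at $E$, a contradiction. Finally, the set of regular energies is open and has countable complement, so it meets $\cE$ in a dense subset of $I$.
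\end{proof}

\section{From approximate to exact solutions}\label{secCorr}

\subsection{Definitions}
Fix $b>d+2$. For $\rho\in[1,\infty]$ define the weights
\[
w_0:=\jx^b\langle x/\rho\rangle^{-b-d},\qquad w_j:=\jx^{-d}\quad(j\geq1),\qquad w:=w_0w_1 .
\]
They satisfy $|\nabla\log w_j|\leq C\jx^{-1}$ uniformly in $\rho$. For a scalar function $W$ and a vector function $\phi$, put
\[
\|W\|_*:=\sum_{n\in\Z^d}\|W\|_{L^\infty(n+[0,1)^d)},\qquad \|\phi\|_{(s)}:=\sum_j\|\jx^s\phi_j/w_j\|_*,
\]
and $\|(\phi,W)\|:=\|\phi\|_{(1)}+\|\jx W\|_*$. All functions in this section are real.

Consider triples $(V_R,\Psi_R,J_R)$ indexed by large integers $R$, where $\Psi_R=(\psi_{R,j})_j$ and $J_R=\mathrm{diag}(E_{R,j})$. Assume that the error $g_R:=(H_{V_R}-J_R)\Psi_R$ is locally bounded. The weights are taken with $\rho=\infty$, $\rho=R$ or $\rho=1$. The sequence is \emph{admissible} if the following hold.
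\begin{enumerate}
\item[(A1)] The functions $\jx V_R$ and $\psi_{R,j}/w_j$ are uniformly bounded, and $J_R$ tends to a simple or paired $J$.
\item[(A2)] Whenever $R_k\to\infty$ and $|x_k|\to\infty$, a subsequence of $\big(\psi_{R_k,j}(x_k+\cdot)/w_j(x_k)\big)_j$ converges locally uniformly to a model for $J$.
\end{enumerate}
The words ``simple'' and ``paired'' refer to the limit $J$. Constants do not depend on $R$.

For $U=(u,\mu)$ with $u,H_0u\in L^1_{\mathrm{loc}}$, define
\[
\cL U:=\big((H_{V_R}-J_R)u+\mu\Psi_R^\sharp,\ \Psi_R\cdot u\big).
\]
Put $\bk:=(\Psi_R^\perp,E_{R,0}-E_{R,1})$ in the paired case and $\bk:=0$ in the simple case. A direct computation gives
\begin{equation}\label{Lk}
\cL\bk=(g_R^\perp,0).
\end{equation}
No component of a model is identically zero. So, by (A2) and contradiction, there is an integer $\ell\geq10d$ such that
\begin{equation}\label{nondeg}
\int_{B(x,\ell/2)}|\psi_{R,j}|\geq w_j(x)/\ell\qquad\text{for all $j$ and all }|x|,R\geq\ell .
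\end{equation}
We use the local seminorms
\[
|U|_x:=\sum_jw_j(x)\int_{B(x,\ell)}|u_j|+w(x)|\mu|,\qquad [U]_x:=\min_{\alpha\in\R}|U-\alpha\bk|_x .
\]
Let $\alpha_x$ be a minimizer, with $\alpha_x:=0$ in the simple case. For a pair of functions such as $\cL U=(f,f')$, we define $|(f,f')|_x$ in the same way, with $\int_{B(x,\ell)}|f'|$ in place of $w(x)|\mu|$.

We have $|\bk|_x\leq Cw(x)$. Integrating $|\alpha_x-\alpha_y||\psi_{R,1}|$ over $B(x,\ell/2)$ and using \eqref{nondeg}, we also get
\begin{equation}\label{chain}
w(x)|\alpha_x-\alpha_y|\leq C([U]_x+[U]_y)\qquad\text{if }|x-y|\leq\ell/2\text{ and }|x|,R\geq\ell .
\end{equation}

\subsection{A local estimate for the adjoint}

\begin{lemma}\label{local}
For an admissible sequence there is $r\geq\ell$ such that, for $|x|,R\geq r^2$ and all $U$,
\[
[U]_x\leq\frac14\sup_{|y-x|\leq r}[U]_y+r\sup_{|y-x|\leq r}|\cL(U-\alpha_x\bk)|_y .
\]
\end{lemma}

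\begin{proof}
Suppose that the estimate fails for every integer $r=k$, at some $R_k,x_k,U_k$. Subtract $\alpha_{x_k}\bk$ from $U_k$ and normalize. Then
\[
|U_k|_{x_k}=[U_k]_{x_k}=1,\qquad [U_k]_y\leq4\quad\text{and}\quad|\cL U_k|_y\leq1/k\quad\text{for }|y-x_k|\leq k .
\]
Since $|x_k|\geq k^2$, the ratios $w_j(y)/w_j(x_k)$ tend to $1$ uniformly on these balls. Summing \eqref{chain} along a chain of points from $x_k$ to $y$ gives $|U_k|_y\leq C\langle y-x_k\rangle$ for $|y-x_k|\leq k/2$.

The functions $w_j(x_k)u_{k,j}(x_k+\cdot)$ and their images under $H_0$ are thus bounded in $L^1_{\mathrm{loc}}$, and the numbers $w(x_k)\mu_k$ are bounded. Along a subsequence they converge to a pair $(u,\mu)$ of at most linear growth. By (A2), and since $V_{R_k}(x_k+\cdot)\to0$, this pair solves the equations of Lemma \ref{liouville} for some model $\Phi$. Hence $(u,\mu)=\alpha(\Phi^\perp,0)$ for a constant $\alpha$. This means that $|U_k-\alpha\bk/w(x_k)|_{x_k}\to0$, which contradicts $[U_k]_{x_k}=1$.
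\end{proof}

\begin{lemma}\label{kernel}
Let $(V,\Psi,J)$ be admissible as a constant sequence, with $\rho=1$ or $\rho=\infty$. Assume that $(H_V-J)\Psi=0$ and that all $(V,E_j)$ are regular. If $\cL U=0$ and $|U|_x$ is polynomially bounded, then $U\in\R\bk$.
\end{lemma}

\begin{proof}
By \eqref{Lk} and Lemma \ref{local}, $[U]_x\leq\frac14\sup_{|y-x|\leq r}[U]_y$ for large $|x|$. Iterating this $\lfloor|x|/2r\rfloor$ times shows that $[U]_x$ decays exponentially. Now sum \eqref{chain} along rays and along large spheres, which are connected since $d\geq2$. We find that $\alpha_x$ converges exponentially fast to a single limit $\alpha$. So $|U-\alpha\bk|_x$ decays exponentially, which forces $\mu=0$. Each component of $u-\alpha\Psi^\perp$ is then an exponentially decaying solution at a regular energy, and it vanishes by (R1).
\end{proof}

\subsection{The correction}

\begin{proposition}\label{correction}
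Let $(V_R,\Psi_R,J_R)$ be admissible. Assume that $(V_R,\Psi_R)$ coincides on $B(0,R)$ with a fixed pair $(V,\Psi)$, where $V\in\cV$ and all $(V,E_j)$ are regular. Assume one of the following.
\begin{enumerate}
\item[(I)] $\rho=\infty$ and $J_R=J$. Moreover $\jx g_{R,0}/w_0\to0$ as $|x|,R\to\infty$, and $\|g_R\|_{(2)}\to0$ once $g_{R,0}$ is replaced by $0$ on $B(0,7R)$.
\item[(II)] $\rho=R$, $J_R=J$ and $\|g_R\|_{(2)}\to0$.
\item[(III)] $\rho=1$ and $\|g_R\|_{(2)}\to0$. In the paired case, $\int\psi_0\psi_1=0$.
\end{enumerate}
Then for large $R$ there are $(\phi_R,W_R)$ with $\|(\phi_R,W_R)\|\to0$ such that $V_R':=V_R+W_R$ and $\Psi_R':=\Psi_R+\phi_R$ satisfy
\[
(H_{V_R'}-J_R)\Psi_R'=0 .
\]
In case \textup{(I)}, the equation with index $0$ is asserted only for $|x|>7R$.
\end{proposition}

\begin{proof}
Let $\mathcal U_R$ be the space of pairs $U=(u,\mu)$, with $u$ a vector of test functions, subject to these restrictions:
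\begin{itemize}
\item $\mu=0$, except in the paired case of (III);
\item in case (I), $u_0$ is supported in $\{|x|>7R\}$;
\item in the paired cases of (II) and (III), $\int u_0\varrho=0$, where
\[
\varrho:=\mathrm{sgn}(\psi_{R,1})\mathbf 1_{B(x_*,\ell/2)},\qquad x_*:=(2\ell\rho,0,\dots,0).
\]
\end{itemize}
We first prove that, for large $R$ and $U\in\mathcal U_R$,
\begin{equation}\label{apriori}
\sup_x\jx^{-2}|U|_x\leq CF,\qquad\text{where }F:=\sup_x\jx^{-1}|\cL U|_x .
\end{equation}

\emph{Step 1: a bound on $\alpha_x$.} Put $S:=\sup_x\jx^{-1}[U]_x$, which is finite, and $\Omega:=\jx^2/w$. We claim that
\begin{equation}\label{hardy}
|\alpha_x|\leq CS\,\Omega(x)\qquad\text{for }|x|\geq2\ell .
\end{equation}
Only the paired case needs proof. By \eqref{chain}, one step of length at most $\ell/2$ changes $\alpha_x$ by at most $CS\Omega(x)/\jx$. Moreover
\[
\Omega\asymp\jx^{-(b-d-2)}\ \text{ for }|x|\leq\rho,\qquad\Omega\asymp\rho^{-b-d}\jx^{2d+2}\ \text{ for }|x|\geq\rho .
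\]
In case (I), $\alpha_y=0$ for large $|y|$, and we sum the increments along a ray from infinity to $x$. In cases (II) and (III), the condition $\int u_0\varrho=0$ and \eqref{nondeg} give $w(x_*)|\alpha_{x_*}|\leq\ell[U]_{x_*}$. We sum the increments from $x_*$ along the sphere $|y|=|x_*|$, and then along a ray to $x$. In every case $\Omega$ grows at a power rate along the ray, up to constant factors. The sum is therefore at most $CS\Omega(x)$, which proves \eqref{hardy}.

\emph{Step 2: the estimate with a compact error.} In all three cases, $\jx g_{R,j}/w_j\to0$ as $|x|,R\to\infty$. By \eqref{Lk} and \eqref{hardy}, $|\cL(\alpha_x\bk)|_y=o(1)\,S\jx$ for $|y-x|\leq r$. So Lemma \ref{local} yields $r_1\geq 2\ell$ such that
\[
\jx^{-1}[U]_x\leq\tfrac34S+CF\qquad\text{for }|x|,R\geq r_1 .
\]
With $T:=\sup_{|x|\leq r_1}|U|_x$, it follows that $S\leq C(F+T)$. Using \eqref{hardy} again,
\begin{equation}\label{compacterr}
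\sup_x\jx^{-2}|U|_x\leq C(F+T).
\end{equation}

\emph{Step 3: removing $T$.} If \eqref{apriori} fails, there are $U_R\in\mathcal U_R$ with $T=1$ and $F\to0$ along a sequence $R\to\infty$. By \eqref{compacterr}, a subsequence converges in $L^1_{\mathrm{loc}}\times\R$ to some $U\neq0$. It satisfies $\cL U=0$ for the triple $(V,\Psi,J)$, and $|U|_x\leq C\jx^2$ for the limiting weights. This triple is admissible as a constant sequence, by (A2) with $R_k\geq|x_k|^2$. It solves $(H_V-E_j)\psi_j=0$ for all $j$, except possibly for $j=0$ in case (I).

In case (I) we have $u_0=0$ and $\mu=0$. Lemma \ref{kernel}, applied to the simple system $(\psi_j)_{j\geq1}$, gives $U=0$. In the other cases it gives $U=\alpha\bk$, which is zero if $J$ is simple. In the paired case of (II), \eqref{nondeg} gives $|\bk|_x\geq\jx^{b-d}/\ell$ for large $|x|$; since $b-d>2$, we get $\alpha=0$. In the paired case of (III), $\varrho$ does not depend on $R$, so $\alpha\int\psi_1\varrho=0$ and again $\alpha=0$. This contradiction proves \eqref{apriori}.

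\emph{Step 4: the linear problem.} Let $\|g\|_{(2)}<\infty$ and $t\in\R$. By \eqref{apriori}, the functional $\cL U\mapsto\int g\cdot u+t\mu$ is well defined on $\cL\,\mathcal U_R$ and bounded by $C(\|g\|_{(2)}+|t|)F$. We have $\jx^{-1}|\cL U|_x\to0$ at infinity. So $\cL\,\mathcal U_R$ lies in a weighted $c_0$-sum of the $L^1$ spaces of unit cubes, whose dual norm is equivalent to $\|(\phi,W)\|$, uniformly in $R$. The Hahn--Banach theorem gives $(\phi,W)$ with $\|(\phi,W)\|\leq C(\|g\|_{(2)}+|t|)$ and
\begin{equation}\label{linear}
(H_{V_R}-J_R)\phi+W\Psi_R=g,\qquad\int\phi\cdot\Psi_R^\sharp=t .
\end{equation}
The first equation holds when tested against any $u$ with $(u,0)\in\mathcal U_R$. The second is present only in the paired case of (III), and so are the scalar entries in the next step.

\emph{Step 5: the nonlinear problem.} For $z=(\phi,W)$ let $Q(z):=(W\phi,\int\phi_0\phi_1)$. In the norm $\|\cdot\|_{(2)}+|\cdot|$, the difference $Q(z)-Q(z')$ is at most $C(\|z\|+\|z'\|)\|z-z'\|$. Let $z_0:=0$, and let $z_1$ solve \eqref{linear} with data $-(g_R,\int\psi_{R,0}\psi_{R,1})$. In case (I) we use the truncated $g_R$, which has the same pairings with $\mathcal U_R$. These data tend to zero, the integral by dominated convergence. Let $z_{n+1}-z_n$ solve \eqref{linear} with data $Q(z_{n-1})-Q(z_n)$. For large $R$, the $z_n$ converge geometrically to a limit $(\phi_R,W_R)$ of norm at most $2\|z_1\|$.

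By construction, $(H_{V_R'}-J_R)\Psi'_R$ annihilates every $u$ with $(u,0)\in\mathcal U_R$. This is the assertion in case (I) and in the simple cases. In the paired cases of (II) and (III), all equations hold except that $(H_{V_R'}-E_{R,0})\psi'_{R,0}=\beta\varrho$ for some $\beta\in\R$. Both $\psi'_{R,0}$ and $\psi'_{R,1}$ lie in $L^2$, so self-adjointness gives
\[
\beta\int\varrho\,\psi'_{R,1}=(E_{R,1}-E_{R,0})\int\psi'_{R,0}\psi'_{R,1}.
\]
On the right, the first factor vanishes in case (II). The second vanishes in case (III), by the scalar equation. Since $\int\varrho\,\psi'_{R,1}>0$ for large $R$ by \eqref{nondeg}, we conclude that $\beta=0$.
\end{proof}

\section{Approximate solutions of Wigner--von Neumann type}\label{secFormal}

A \emph{design} consists of a finite set $\cP\subset\cY$ and, for each $Y\in\cP$, two smooth functions. These are an \emph{amplitude} $c_Y=(c_\xi)_{\xi\in Y}:\R^d\to\R^m\setminus\{0\}$ and a \emph{switch} $s_Y:\R^d\to[0,1]$, which satisfy
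\begin{equation}\label{symbol}
|\partial^\gamma c_Y|\leq C_\gamma\jx^{-|\gamma|}|c_Y|,\qquad|\partial^\gamma s_Y|\leq C_\gamma\jx^{-|\gamma|}
\end{equation}
for all multi-indices $\gamma$. The size of the potential will be governed by
\[
\tau_Y:=|c_Y|^{-1}\sum_{\xi\in Y}|v(\xi)\cdot\nabla c_\xi| ,
\]
which involves each $c_\xi$ only through its derivative in the direction of its own velocity.

\begin{lemma}\label{formal}
To every design one can associate real functions $V^\circ$ and $\psi_Y^\circ$, $Y\in\cP$, such that:
\begin{enumerate}
\item[(F1)] $\psi^\circ_Y=\sum_{\xi\in Y}c_\xi\cos(\xi\cdot x)+O(\jx^{-1}|c_Y|)$. On $\R^d$, also $\nabla\psi_Y^\circ=O(|c_Y|)$.
\item[(F2)] $V^\circ=V^{(1)}+O(\jx^{-2})$, where $|V^{(1)}|\leq6m^2\sum_Y\tau_Y$. Here $V^{(1)}=\sum_\eta\beta_\eta(x)e^{\i\eta\cdot x}$, summed over the momenta $\eta=\pm(\xi+\xi')$ with $\xi,\xi'$ in a common family, and $\partial^\gamma\beta_\eta=O(\jx^{-1-|\gamma|})$.
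\item[(F3)] $|(H_{V^\circ}-E_Y)\psi_Y^\circ|\leq C|c_Y|\big((1-s_Y)(\tau_Y+\jx^{-2})+\jx^{-d-3}\big)$.
\item[(F4)] The values at $x$ depend only on the design near $x$. A family whose switch vanishes near $x$ can be deleted without changing $V^\circ(x)$ or the other $\psi^\circ_Y(x)$.
\end{enumerate}
The constants are uniform when the $C_\gamma$ stay bounded and the momenta stay close to those of a fixed design.
\end{lemma}

\begin{proof}
Put $q:=d+2$. We look for finite sums
\[
V^\circ=\sum_{p=1}^qV^{(p)},\qquad V^{(p)}=\sum_{k\in\Z^X}V_{p,k}\,e^{\i\eta_k\cdot x},\qquad\psi^\circ_Y=\sum_{p=0}^q\sum_{k\in\Z^X}a^Y_{p,k}\,e^{\i\eta_k\cdot x}.
\]
We require $V_{p,k}=O(\jx^{-p})$ and $a^Y_{p,k}=O(\jx^{-p}|c_Y|)$, with each derivative gaining a factor $\jx^{-1}$. The coefficients at $k$ and $-k$ are to be complex conjugate. In $V^\circ$, the index $k$ has an even sum over every family. In $\psi_Y^\circ$, it has an odd sum over $Y$. Let $\mathbf 1_\xi$ denote the basis vectors of $\Z^X$. We start with $a^Y_{0,\pm\mathbf 1_\xi}:=c_\xi/2$ for $\xi\in Y$, and $a^Y_{0,k}:=0$ otherwise.

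Taylor's formula gives
\[
H_0(ae^{\i\eta\cdot x})=e^{\i\eta\cdot x}\sum_{|\gamma|\leq q}\frac{\partial^\gamma h(\eta)}{\gamma!}(-\i\partial)^\gamma a,
\]
up to an error bounded by the derivatives of $a$ of order $q+1$ near $x$. The terms of order $p\geq1$ in $(H_{V^\circ}-E_Y)\psi_Y^\circ$ therefore cancel if
\begin{equation}\label{recursion}
(h(\eta_k)-E_Y)\,a^Y_{p,k}+\sum_{k'}V_{p,k-k'}\,a^Y_{0,k'}=r^Y_{p,k}.
\end{equation}
The right side is determined by the lower orders and satisfies the bounds required of $a^Y_{p,k}$. By (G2), the factor $h(\eta_k)-E_Y$ vanishes only for $k=\pm\mathbf 1_\xi$ with $\xi\in Y$.

For each $Y$ write $c:=c_Y$ and $r:=(r^Y_{p,\mathbf 1_\xi})_{\xi\in Y}$. The complex symmetric matrix
\[
B^Y:=2\,\frac{rc^T+cr^T}{|c|^2}-2\,\frac{(c\cdot r)\,cc^T}{|c|^4}
\]
satisfies $B^Yc=2r$, and its entries are at most $6|r|/|c|$ in modulus. Set
\[
V^{(p)}:=\sum_Ys_Y\sum_{\{\xi,\xi'\}\subset Y}2\,\mathrm{Re}\big(B^Y_{\xi\xi'}e^{\i(\xi+\xi')\cdot x}\big),
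\]
where the inner sum runs over unordered pairs, including $\xi=\xi'$. At $k=\pm\mathbf 1_\xi$, the left side of \eqref{recursion} then equals $s_Yr^Y_{p,k}$. We put $a^Y_{p,k}:=0$ for these $k$, and solve \eqref{recursion} by division for all other $k$. Conjugation symmetry is preserved because $h$ is real and even.

The only uncancelled terms of order at most $q$ are the $(1-s_Y)r^Y_{p,\pm\mathbf 1_\xi}$. For $p=1$ we have $r^Y_{1,\mathbf 1_\xi}=\frac{\i}{2}v(\xi)\cdot\nabla c_\xi$. This gives (F2) and (F3). The remaining statements are clear from the recursion, which involves finitely many denominators.
\end{proof}

\section{Adding and splitting embedded eigenvalues}\label{secOps}

\subsection{States}
For a momentum $\xi$, write $x=x_\parallel+x_\perp$ for the decomposition parallel and orthogonal to $v(\xi)$. For any finite set of families, (G1) gives $\kappa\in(0,1]$ such that
\begin{equation}\label{kappa}
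\text{at each $x$, all but at most one of their momenta satisfy }|x_\perp|\geq\kappa|x| .
\end{equation}
An amplitude is \emph{conical} if, for large $|x|$,
\begin{equation}\label{conical}
c_\xi=C_Y\big(1+\theta_Y^2|x_\parallel|^2+|x_\perp|^2\big)^{-d/2},\qquad C_Y>0,\quad0<\theta_Y\leq1 .
\end{equation}
This expression satisfies
\begin{equation}\label{cost}
|x|\,|v(\xi)\cdot\nabla\log c_\xi|\leq d\nu\min\big(1,\theta_Y^2|x|^2/|x_\perp|^2\big).
\end{equation}

A \emph{state} is a solution of $(H_V-J)\Psi=0$ together with a design, subject to these conditions:
\begin{itemize}
\item $V\in\cV$, the matrix $J$ is simple or paired, and all $(V,E_j)$ are regular;
\item the design consists of distinct families $Y_j$ of energy $E_j$, one for each index $j$, with conical amplitudes and switches equal to $1$;
\item with $\Psi^\circ:=(\psi^\circ_{Y_j})_j$, the pair $(\phi,W):=(\Psi-\Psi^\circ,V-V^\circ)$ has finite norm for $\rho=1$.
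\end{itemize}
The $\psi_j$ are then linearly independent $L^2$ eigenfunctions, by (F1). A \emph{growing state} is defined in the same way, except that $\rho=\infty$, the exponent $b$ is an even integer, and
\begin{equation}\label{growing}
c_\xi=|x_\perp|^b+\chi(|x|)\qquad\text{for }\xi\in Y_0 .
\end{equation}
Since $x_\perp$ is constant in the direction $v(\xi)$, this amplitude has $\tau_{Y_0}=0$ for $|x|\geq2$.

The \emph{load} $\Lambda$ of a state is the supremum over $x$ of the left side of \eqref{cost}, computed for \eqref{conical} and summed over the momenta of all conical families. Thus $|x|\sum_Y\tau_Y\leq\Lambda$ for large $|x|$. A state is \emph{light} if $J$ is simple and $\Lambda\leq2d\nu$. Note that this bound does not depend on the number of eigenvalues.

\subsection{Gluing}\label{gluing}
The four operations follow one pattern. We start from a state or growing state, and choose a new design for each large $R$, with \eqref{symbol} uniform in $R$. On $\{|x|\leq3R\}$ the old families keep their amplitudes and switches, and any new family has switch $0$. Let $V_R^\circ$ be the potential of the new design. Unless stated otherwise, $\Psi_R^\circ$ is the vector of its functions $\psi^\circ_{Y_j}$, and $J_R$ is constant. We set
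\[
V_R:=V_R^\circ+\chi_RW,\qquad\Psi_R:=\Psi_R^\circ+\chi_RG\phi .
\]
The matrix $G$ commutes with $J$, and it is the identity except in the splitting. A newly created component gets no second term.

By (F4), on $\{|x|<3R\}$ we have $V_R^\circ=V^\circ$ and, for the old components, $\Psi_R^\circ=G\Psi^\circ$. In particular $(V_R,\Psi_R)$ agrees on $B(0,R)$ with a fixed pair. With $g^\circ:=(H_{V^\circ}-J)\Psi^\circ$, we have
\[
(H_{V^\circ+\chi_RW}-J)(\Psi^\circ+\chi_R\phi)=(1-\chi_R)g^\circ+[H_0,\chi_R]\phi+(\chi_R^2-\chi_R)W\phi .
\]
The right side tends to $0$ in $\|\cdot\|_{(2)}$. Indeed, the commutator gains a factor $R^{-1}$, so each term is bounded by the tail of a convergent sum. On $\R^d$ this uses $\|\nabla\phi\|_{(1)}<\infty$, which follows from $H_0\phi=(J-V)\phi-W\Psi^\circ-g^\circ$. This controls the old components of $g_R$ on $\{|x|\leq5R/2\}$, up to the term $(J-J_R)\Psi_R$. On $\{|x|\geq5R/2\}$ we have $g_R=(H_{V_R^\circ}-J_R)\Psi_R^\circ$, and the remainder $\jx^{-d-3}$ in (F3) contributes $O(R^{-1})$ to $\|g_R\|_{(2)}$.

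Admissibility follows from (F1). Indeed $\phi_j/w_j\to0$ at infinity, the amplitudes vary slowly by \eqref{symbol}, and the phases $e^{\i\xi\cdot x_k}$ converge along a subsequence. In all our designs $c_\xi\asymp|c_Y|$ where $|x_\perp|\geq\kappa|x|$ and $|x|$ is large. So by \eqref{kappa}, at most one coefficient vanishes in each family that survives in the limit. It remains to check in each case that the limiting vectors $e_Y$ span. This is automatic when $|c_{Y_j}|\asymp w_j$ for all $j$.

Proposition \ref{correction} then gives $V_R'$ and $\Psi_R'$. We have $V_R'\to V$ uniformly, and the components with $w_j=\jx^{-d}$ converge in $L^2$ to those of $G\Psi$. By (F2),
\[
\sup\jx|V_R'|\leq\max\Big(\sup\jx|V|,\ 6m^2\sup_{|x|\geq R}|x|\sum_Y\tau_Y\Big)+o(1).
\]
We shall check in each operation that, for large $R$,
\begin{equation}\label{budget}
\sup_{|x|\geq R}|x|\sum_Y\tau_Y\leq C_1\nu,\qquad\text{with $C_1$ depending only on $d$.}
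\end{equation}
We now fix $c_d:=(7m^2C_1)^{-1}$. Then $6m^2C_1\nu<A$, so $V_R'\in\cV$ for large $R$. The energies stay regular because regularity is open. Finally, once $R$ is fixed, (F4) allows us to reset to $1$ the switches that equal $1$ near infinity, and to delete the families whose switch vanishes near infinity. This changes the approximate solution only on a bounded set.

\subsection{Birth}
Start from a light state with energies $E_1,\dots,E_N$, where $N=0$ is allowed. Let $E_0\in\cE$ be such that $(V,E_0)$ is regular, and let $E_0$ be either equal to $E_1$ or different from all the $E_j$. Let $M$ be the exponent in \eqref{reg} for $(V,E_0)$, and fix an even integer $b>M+d+2$. Add an unused family $Y_0$ of energy $E_0$, with amplitude \eqref{growing} and switch $1-\chi_{3R}$.

Take $\rho=\infty$. Then $|c_{Y_0}|\asymp w_0$, and \eqref{budget} holds since $\tau_{Y_0}=0$ for $|x|\geq2$. By (F3), $g_{R,0}/w_0=O(\jx^{-2}+|W|)$ everywhere, and $g_{R,0}/w_0=O(\jx^{-d-3})$ for $|x|\geq6R$. So case (I) applies.

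Fix a large $R$. The function $f:=(H_{V_R'}-E_0)\big((1-\chi_{8R})\psi'_{R,0}\big)$ is bounded and compactly supported. By (R2) there is $\phi'=O(\jx^{M+1})$ with $(H_{V_R'}-E_0)\phi'=f$. Replace $\psi'_{R,0}$ by $(1-\chi_{8R})\psi'_{R,0}-\phi'$, which solves its equation everywhere. Our choice of $b$ gives $\|\jx\phi'/w_0\|_*<\infty$. We have obtained a growing state.

\subsection{Trapping}
Start from the growing state just obtained. Let $\mathsf p$ be smooth and nondecreasing on $[0,\infty)$, with $\mathsf p(t)=t^b$ for $t\leq3$ and $\mathsf p$ constant for $t\geq4$. Put $K:=4/\kappa$. For $\xi\in Y_0$, change the amplitude to
\[
c_\xi:=\chi(|x|)+R^b\Big(\chi_{KR}\ \mathsf p(|x_\perp|/R)+(1-\chi_{KR})\,\mathsf p(4)\,(KR/\jx)^d\Big).
\]
Take $\rho=R$. Then $|c_{Y_0}|\asymp w_0$, and \eqref{symbol} holds uniformly in $R$ by scaling.

We check \eqref{budget}. For $2\leq|x|\leq KR$ we have $\tau_{Y_0}=0$. For $KR\leq|x|\leq2KR$, \eqref{kappa} gives $|c_{Y_0}|\geq3^{-d}\mathsf p(4)R^b$. In the same region $|x||v(\xi)\cdot\nabla c_\xi|\leq C\nu\,\mathsf p(4)R^b$ with $C$ depending only on $d$, because the derivative does not fall on $\mathsf p$. For $|x|\geq2KR$ the amplitude is conical with $\theta=1$. So \eqref{budget} holds, with a constant independent of $b$ and $\kappa$. Case (II) gives a state of load at most $(2+m)d\nu$.

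\subsection{Splitting}
Start from the state just obtained, and assume that it is paired, with $E_0=E_1=E$. Let $f_1:=\psi_1/\|\psi_1\|_2$, and let $f_0$ be a real unit vector in the span of $\psi_0,\psi_1$ orthogonal to $f_1$. Define an invertible matrix $G$ by
\[
G(\psi_0,\psi_1)=2^{-1/2}(f_1+f_0,\ f_1-f_0),
\]
and let it act as the identity on the other components. The two functions on the right are orthonormal.

Choose two unused families $Z_*$ and $Z_1$ of energy $E$. Since $E$ is not a critical value, Lemma \ref{generic} provides families $Z_0=Z_0(R)\in\cY$ that converge to $Z_*$ and have energies $E+\delta_R$ with $0<|\delta_R|\leq R^{-4d-9}$. Put $J_R:=\mathrm{diag}(E+\delta_R,E,E_2,\dots,E_N)$. Fix a smooth $\lambda:(0,\infty)\to(0,1]$, depending only on $d$, with $\lambda(t)=1$ for $t\leq1$ and $\lambda(t)=t^{-2d-5}$ for $t\geq2$. We change the design as follows.
\begin{itemize}
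\item The amplitudes of $Y_0,Y_1$ are multiplied by $\lambda(\jx/R^2)$, and their switches become $\chi_{3R^4}$.
\item The families $Z_0,Z_1$ are added, with $c_\xi:=\lambda(R^2/\jx)\jx^{-d}$ and switches $1-\chi_{3R}$.
\end{itemize}
The components $0$ and $1$ of $\Psi_R^\circ$ are defined to be
\[
\chi_{R^4}\,G(\psi^\circ_{Y_0},\psi^\circ_{Y_1})+(1-\chi_{7R})\,(\psi^\circ_{Z_0},\psi^\circ_{Z_1}).
\]
Take $\rho=1$. The old pair has full strength where $\jx\leq R^2$, and the new pair has full strength where $\jx\geq R^2$. So the limiting vectors $e_Y$ span, and the sequence is admissible for the paired limit $J$.

Each of these four waves is used only where its switch equals $1$. Besides the errors discussed in Section \ref{gluing}, there are three more.
\begin{itemize}
\item The commutator with $\chi_{7R}$ is $O(R^{-2d-5}w_1)$ and lives where $|x|\asymp R$.
\item The commutator with $\chi_{R^4}$ is $O(R^{-4d-10}w_1)$ and lives where $|x|\asymp R^4$.
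\item The shift of energy acting on the old pair is $O(|\delta_R|w_1)$ and lives where $|x|\leq2R^4$.
\end{itemize}
Their contributions to $\|g_R\|_{(2)}$ are $O(R^{-d-3})$, $O(R^{-2})$ and $O(R^{-1})$. Only four families have been changed or added, and $t\lambda'(t)/\lambda(t)$ is bounded, so \eqref{budget} holds.

Case (III) gives a state with the simple matrix $J_R$, the families $Z_0,Z_1,Y_2,\dots,Y_N$, and load at most $(2+2m)d\nu$. As $R\to\infty$, its first two eigenfunctions converge in $L^2$ to $2^{-1/2}(f_1\pm f_0)$.

\subsection{Narrowing}
Start from a state with simple $J$ and $\Lambda\leq(2+2m)d\nu$. Let $\tilde c_\xi$ be given by \eqref{conical}, with the same constants $C_Y$ and a common small $\theta$. By \eqref{kappa} and \eqref{cost}, the corresponding load is at most $d\nu(1+|X|\theta^2\kappa^{-2})$. Fix $\theta$ so that this is at most $2d\nu$. For $|x|\geq R^2$, replace every $c_\xi$ by
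\[
c_\xi^{\,t}\,\tilde c_\xi^{\,1-t},\qquad t(x):=\chi\Big(\frac{\log|x|}{2\log R}\Big).
\]
The function $\log(\tilde c_\xi/c_\xi)$ is bounded there, and $|x||\nabla t|=O(1/\log R)$. Hence
\[
|x|\sum_Y\tau_Y\leq\max(\Lambda,2d\nu)+O(1/\log R)\qquad\text{for }|x|\geq R,
\]
which gives \eqref{budget}. Case (III) yields a light state with the same energies.

\subsection{Wave operators}
Put $\cW_V(t):=e^{\i tH_V}e^{-\i tH_0}$. Fix a dense sequence $(\varphi_l)$ in the unit ball of $L^2(\X)$, and define the metric
\[
\mathrm{dist}(V,V'):=\|V-V'\|_\infty+\sum_{l\geq1}2^{-l}\sup_{t\in\R}\|(\cW_V(t)-\cW_{V'}(t))\varphi_l\|_2 .
\]

\begin{lemma}\label{wave}
In each of the four operations, the wave operators exist for $V$ and for $V_R'$, and $\mathrm{dist}(V_R',V)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
We use Cook's method with a corrector. By (F2), $V_R'=\sum_\eta\beta_\eta e^{\i\eta\cdot x}+V^s$, where $|V^s|\leq C\jx^{-2}+|W|+|W_R|$. Each $\eta$ is nonzero by (G2), so the analytic function $h-h(\cdot+\eta)$ is not identically zero. Let $\widehat f$ be smooth, with compact support in the open set where $v$ and all these functions are nonzero. Such $f$ are dense. Define $f_\eta$ by $\widehat f_\eta:=\widehat f/(h-h(\cdot+\eta))$, and put
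\[
f(t):=e^{-\i tH_0}f+\sum_\eta\beta_\eta e^{\i\eta\cdot x}e^{-\i tH_0}f_\eta .
\]
Then
\[
(H_{V_R'}-\i\partial_t)f(t)=V^se^{-\i tH_0}f+\sum_\eta\big([H_0,\beta_\eta]+V_R'\beta_\eta\big)e^{\i\eta\cdot x}e^{-\i tH_0}f_\eta .
\]
By non-stationary phase, there is $c>0$ such that the free waves decay faster than any power of $|t|$ on $\{|x|\leq c|t|\}$. So the right side has $L^2$ norm at most $Ct^{-2}+C\sup_{|x|\geq c|t|}(|W|+|W_R|)$, and $\|f(t)-e^{-\i tH_0}f\|_2\leq C/|t|$. Integrating, we obtain for $t,t'\geq T\geq1$, and likewise for $t,t'\leq-T$,
\[
\|(\cW_{V_R'}(t)-\cW_{V_R'}(t'))f\|_2\leq CT^{-1}+C\big\|\mathbf 1_{|x|\geq cT}\,\jx(|W|+|W_R|)\big\|_* .
\]
The same bound holds for $V$, with $W_R$ omitted. So the wave operators exist.

The constant is uniform for large $R$. In the splitting, where some $\eta$ depend on $R$, this holds if we choose $f$ for their limits. The right side therefore tends to $0$ as $T,R\to\infty$. For $|t|\leq T$ we have $\|\cW_{V_R'}(t)-\cW_V(t)\|\leq T\|V_R'-V\|_\infty$. Together these give $\sup_t\|(\cW_{V_R'}(t)-\cW_V(t))f\|_2\to0$ for a dense set of $f$, hence for all $f$.
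\end{proof}

We summarize the section. Write $\widetilde\psi:=\psi/\|\psi\|_2$.

\begin{proposition}\label{step}
Let a light state with potential $V$ and energies $E_1,\dots,E_N$ be given, and let $\epsilon>0$. In each situation below there is a light state $(V',\Psi')$ with energies $E_0,E_1,\dots,E_N$ and $\mathrm{dist}(V',V)<\epsilon$.
\begin{enumerate}
\item[(a)] \emph{Adding.} The energy $E_0$ is any prescribed element of $\cE\setminus\{E_1,\dots,E_N\}$ with $(V,E_0)$ regular, and $\|\widetilde\psi_j'-\widetilde\psi_j\|_2<\epsilon$ for $j\geq1$.
\item[(b)] \emph{Splitting} ($N\geq1$). The energy $E_0$ satisfies $0<|E_0-E_1|<\epsilon$. We have $\|\widetilde\psi_j'-\widetilde\psi_j\|_2<\epsilon$ for $j\geq2$, and
\[
\big\|2^{-1/2}(\widetilde\psi_0'+\widetilde\psi_1')-\widetilde\psi_1\big\|_2<\epsilon .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), apply birth, trapping and narrowing. For (b), apply birth at the energy $E_1$, then trapping, splitting and narrowing. Each time, take $R$ large after the previous operation has been completed.
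\end{proof}

\section{Proof of the main theorems}\label{secProof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The compactly supported elements of $\cV$ are uniformly dense among the potentials satisfying \eqref{coulomb}. Let $V_0$ be one of them, and let $\epsilon_0>0$. With $N=0$ and the empty design, $V_0$ defines a light state. Let $I_1,I_2,\dots$ be the open intervals with rational endpoints contained in $I$.

We construct light states with potentials $V_n$, whose energies are the leaves of $n$ binary trees. Stage $n$ has two parts. First, by Lemma \ref{carleman} and Proposition \ref{step}(a), we add an energy in $I_n$. It is the root of the $n$th tree. We then choose $0<\epsilon_n\leq\epsilon_{n-1}/4$ such that $10\epsilon_n$ is smaller than all gaps between the current energies, and smaller than the distance from the new root to $\partial I_n$. Second, we split each current energy once, by Proposition \ref{step}(b) after relabelling.

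After stage $n$, the tree with number $l\leq n$ has $2^{n-l+1}$ leaves. Let $f_{l,n}$ be $2^{-(n-l+1)/2}$ times the sum of the normalized eigenfunctions at these leaves. It is a unit vector, and its spectral measure for $H_{V_n}$ is the uniform probability measure on the leaves. We take the tolerances in stage $n$ so small that
\begin{itemize}
\item each energy created by splitting is within $\epsilon_n$ of its parent,
\item $\mathrm{dist}(V_n,V_{n-1})\leq2^{-n}\epsilon_0$,
\item $\|f_{l,n}-f_{l,n-1}\|_2\leq2^{-n}$ for $l<n$.
\end{itemize}

Then $V_n$ converges uniformly to a potential $V$ which satisfies \eqref{coulomb} and $\|V-V_0\|_\infty\leq\epsilon_0$. Also $f_{l,n}$ converges to a unit vector $f_l$. The spectral measures of $f_{l,n}$ for $H_{V_n}$ converge weakly to the spectral measure $\mu_l$ of $f_l$ for $H_V$.

The descendants of a leaf present after stage $n$ stay within $2\epsilon_{n+1}$ of it. The closed intervals of this radius around the leaves are disjoint. So $\mu_l$ is carried by $2^{n-l+1}$ intervals of length $4\epsilon_{n+1}\leq4^{-n}\epsilon_0$, and gives each of them mass $2^{-(n-l+1)}$. Letting $n\to\infty$, we see that $\mu_l$ has no atoms and is carried by a Lebesgue null set. Its support lies in $I_l$. Thus $\sigma_{\mathrm{sc}}(H_V)$ meets every $I_l$, and being closed it contains $\overline I$. Since $h^{-1}(\mathcal T)$ is nowhere dense, $\overline I\supset\{h(\xi):|v(\xi)|<\nu\}$. This proves (1).

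For each $l$, the functions $\cW_{V_n}(t)\varphi_l$ converge to $\cW_V(t)\varphi_l$ uniformly in $t$. They have limits as $t\to\pm\infty$ by Lemma \ref{wave}, so the wave operators exist for $V$. Hence $\sigma(H_0)\subset\sigma_{\mathrm{ac}}(H_V)\subset\sigma_{\mathrm{ess}}(H_V)=\sigma(H_0)$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For both lattice operators $|\nabla h|\leq\sqrt d$. Apply Theorem \ref{thm2} with $c_dA>\sqrt d$, and use $\sigma_{\mathrm{sc}}(H_V)\subset\sigma_{\mathrm{ess}}(H_V)=\sigma(H_0)$.
\end{proof}

\section{Appendix: Existence of generic momenta}\label{secApp}

We begin with a rigidity property of the energy surfaces.

\begin{lemma}\label{rigid}
Let $E\notin\mathcal T$, $E'\neq-E$ and $\eta\in\widehat\X$. Let $k\geq1$ be an integer, and assume that $k=1$ or $E'=E$. If $h(\eta+k\xi)=E'$ for all $\xi$ in a nonempty open subset of $\Sigma_E$, then $k=1$ and $\eta=0$.
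\end{lemma}

\begin{proof}
On $\R^d$, the function $\eta\cdot\xi$ is constant on an open piece of a sphere. So $\eta=0$ and $k^2E=E'$, whence $k=1$.

On a lattice, fix two coordinates, say $1$ and $2$. Each of the conditions $\sin\xi_j=0$ and $\cos(\eta_j+k\xi_j)=0$ defines a subset of $\Sigma_E$ of dimension at most $d-2$. For $\Delta$, so does $\cos\xi_1+\cos\xi_2=0$. Choose a point of the open set outside these subsets, and freeze $\xi_3,\dots,\xi_d$. We obtain an arc parametrized by $y=y_1:=\cos\xi_1$. On it, $y_2:=\cos\xi_2$ equals $t-y$ with $t\neq0$ in the case of $\Delta$, and $t/y$ with $0<|t|<1$ in the case of $D$.

None of $1-y_1^2$, $1-y_2^2$ and their product is a square in $\mathbb C(y)$. Hence $1$, $\sin\xi_1$, $\sin\xi_2$ and $\sin\xi_1\sin\xi_2$ are linearly independent over $\mathbb C(y)$. In terms of Chebyshev polynomials,
\[
\cos(\eta_j+k\xi_j)=\cos\eta_j\,T_k(y_j)-\sin\eta_j\,\sin\xi_j\,U_{k-1}(y_j),\qquad j=1,2 .
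\]
For $\Delta$ the sum of these two functions is constant, and for $D$ their product is a nonzero constant. In both cases the independence forces $\sin\eta_1=\sin\eta_2=0$.

For $\Delta$, the polynomial $\cos\eta_1\,T_k(y)+\cos\eta_2\,T_k(t-y)$ is thus constant. Its coefficient of $y^{k-1}$ is a nonzero multiple of $t$. So $k=1$, and then $\cos\eta_1=\cos\eta_2$. For $D$, the rational function $T_k(y)T_k(t/y)$ is a nonzero constant. So $T_k$ has no nonzero root, and again $k=1$. This applies to every pair of coordinates, and in both cases it gives $h(\eta+\cdot)=\pm h$. The minus sign is excluded by $E'\neq-E$. The plus sign means that $\eta=0$ in $\widehat\X$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{generic}]
For each $E\in\cE$ draw infinitely many families. All momenta are independent, and distributed according to normalized surface measure on $\Sigma_E\cap\{|v|<\nu\}$. Almost surely the families of each energy are dense. There are countably many finite subcollections, so it suffices to show that a fixed one satisfies (G1)--(G3) almost surely.

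All sets below are semialgebraic; on a lattice we use the coordinates $\cos\xi_j,\sin\xi_j$. We use the standard dimension theory of such sets \cite{BCR}. In particular, a semialgebraic subset of $\Sigma_E$ with empty interior has dimension at most $d-2$ and measure zero.

(G1). Let $a\in\R^d\setminus\{0\}$. Suppose that $a\cdot v=0$ on an open piece of $\Sigma_E$. Then the constant field $a$ is tangent to it, so $h(ta+\xi)=E$ on a smaller piece for small $t\neq0$. This contradicts Lemma \ref{rigid}. Hence each velocity almost surely avoids the span of any $d-1$ others.

(G2). Let $k_\xi\neq0$ with $\xi\in Y$. Since $h$ is even, we may assume $k_\xi>0$. Condition on the other momenta and write $\eta_k=\eta+k_\xi\xi$. The equation $\eta_k=0$ has finitely many solutions $\xi$, which proves the first claim. By Lemma \ref{rigid}, the event $h(\eta_k)=E_Y$ has conditional probability zero unless $k_\xi=1$ and $\eta=0$. When the entries of $k$ have total modulus at least $2$, this exception has probability zero by the first claim.

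(G3). If (G3) fails, there are $Y$, a point $\zeta\in\Sigma_{E_Y}\setminus\pm X$, and $3d$ momenta $\xi\in Y$ with partners $\pi(\xi)\in\pm X\setminus\{\xi\}$, such that
\begin{equation}\label{partner}
h(\zeta+\xi-\pi(\xi))=h(\pi(\xi)).
\end{equation}
Join two of these $3d$ momenta by an edge if one is, up to sign, the partner of the other. Every subgraph has at most as many edges as vertices, so the graph is $3$-colorable. Hence there is a set $Z$ of $d$ of these momenta such that, for each $\xi\in Z$, either $\pi(\xi)=-\xi$ or $\pi(\xi)\in\pm(X\setminus Z)$.

There are finitely many combinatorial choices of $Y$, $Z$ and $\pi|_Z$. Fix one, and consider the set of all $(\zeta,X)$ with $\zeta\in\Sigma_{E_Y}\setminus\pm X$ that satisfy \eqref{partner} for $\xi\in Z$. Freeze $\zeta$ and the momenta outside $Z$. The equation for $\xi\in Z$ is then either $h(\zeta+2\xi)=E_Y$, or $h(\eta+\xi)=E'$ with $\eta=\zeta-\pi(\xi)\neq0$ and $E'\in\cE$. By Lemma \ref{rigid}, it confines $\xi$ to a set of dimension at most $d-2$. The whole set therefore has dimension at most
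\[
(d-1)(1+|X|-d)+d(d-2)=(d-1)|X|-1 .
\]
The space of all $X$ has dimension $(d-1)|X|$, so the projection of our set to it is null.
\end{proof}

\end{document}
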